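\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.75]{geometry}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{LemA}{Lemma A}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ass}[Thm]{Assumption}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\coker}{coker}

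\title{The weak Leopoldt conjecture and Jannsen's conjecture\\ for regular Galois representations over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a CM field, $p$ an odd prime and $V$ a geometric $p$-adic Galois representation of $F$ with distinct Hodge--Tate weights. Under a potential diagonalizability assumption above $p$, we prove the weak Leopoldt conjecture for $V$. The rank is arbitrary, and we assume neither self-duality nor automorphy nor anything about the residual representation. If $V$ is moreover polarizable and strongly irreducible, we prove the vanishing predicted by Jannsen and by Bloch and Kato for every twist whose Hodge--Tate weights are at least $2$. The main tool is an automorphy theorem for reducible representations whose constituents are joined by enough Selmer classes.
\end{abstract}

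\section{Introduction}
Let $F$ be a number field, $p$ an odd prime and $V$ a $p$-adic representation of $G_{F,S}$, where the finite set $S$ contains the places above $p$. We study the vanishing of $H^2(G_{F,S},V)$. For adjoint representations this group contains the obstructions of deformation theory. Guiraud \cite{Gui} proved, under some hypotheses, that the polarized obstruction group of a regular algebraic conjugate self-dual cuspidal (RACSDC) automorphic representation vanishes even modulo $p$, for a set of primes of density one. He pointed out that such results are instances of a conjecture of Jannsen \cite[Conjecture 1]{Jan}: if $X/F$ is smooth and projective, with good reduction outside $S$, then
\[
H^2\bigl(G_{F,S},H^i(X_{\overline F},\Q_p(j))\bigr)=0\qquad\text{for } j>i+1\text{ and for } 2j<i+1 .
\]
Adjoint representations belong to the second range, and their Selmer groups are by now well understood \cite{All,NT,Tho22,AHTW}.

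Our subject is the first range. There all Hodge--Tate weights are at least $2$, the cyclotomic character having weight $1$. By duality the conjecture amounts to $H^1_f(F,V^\vee(1))=0$, which is the prediction of \cite{BK} at these non-critical integers. The weaker assertion that $H^2(G_{F,S},V(j))=0$ for almost all $j$ is equivalent to the \emph{weak Leopoldt conjecture} for $V$, which says that $H^2_{\mathrm{Iw}}(F(\mu_{p^\infty})/F,V)$ is a torsion Iwasawa module \cite[Appendix B]{PR}. The principal earlier results concern the following cases:
\begin{itemize}
\item Tate twists of Artin representations, for which Soul\'e \cite{Sou} settled the whole first range using $K$-theory;
\item Hecke characters of imaginary quadratic fields and elliptic modular forms, for which the weak Leopoldt conjecture is known, see \cite{Bars,Kato};
\item some other representations of small rank, such as Rankin--Selberg products of two modular forms under additional hypotheses \cite{KLZ}.
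\end{itemize}
The last two items rest on Euler systems.

In this article we treat representations of any rank. From now on $F$ is an imaginary CM field; totally real fields are covered by restriction. We make the following assumption.

\begin{Ass}\label{ass}
$V$ is semisimple, de Rham and regular, i.e.\ its Hodge--Tate weights at each embedding of $F$ are distinct. For $v\mid p$, every subquotient of the restriction of $V$ to an open subgroup of $G_{F_v}$ is potentially diagonalizable in the sense of \cite[\S1.4]{BLGGT}.
\end{Ass}

The local condition holds in the Fontaine--Laffaille range and for potentially crystalline ordinary representations \cite[Lemma 1.4.3]{BLGGT}. A regular compatible system therefore satisfies the assumption for all but finitely many $p$. Our main results are:

\begin{Thm}\label{A}
Let $V$ satisfy Assumption \ref{ass}, with dimension $n$ and Hodge--Tate weights in $[-L,L]$. Then
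\[
H^1_f(F,V^\vee(-m))=0\qquad\text{for all } m\ge n(2L+1).
\]
In particular, the weak Leopoldt conjecture holds for $V$.
\end{Thm}

\begin{Thm}\label{B}
Let $V$ satisfy Assumption \ref{ass}. Suppose that $V$ is polarizable (which includes oddness, see Section \ref{not}), that it is irreducible on $G_{F^{\mathrm{ab}}}$, and that all its Hodge--Tate weights are at least $2$. Then
\[
H^1_f(F,V^\vee(1))=0,\qquad \dim H^1_f(F,V)=[F^+:\Q]\dim V,
\]
and $H^2(G_{F,S},V)$ injects into $\bigoplus_{v\in S}H^2(F_v,V)$.
\end{Thm}

\begin{Cor}\label{cor}
\begin{enumerate}
\item Let $\pi$ be a RACSDC representation of $\GL_n(\mathbb A_F)$. For all but finitely many places $\lambda$ of its coefficient field, the weak Leopoldt conjecture holds for $r_{\pi,\lambda}$. If moreover $r_{\pi,\lambda}$ is irreducible on $G_{F^{\mathrm{ab}}}$, then $H^2(G_{F,S},r_{\pi,\lambda}(j))=0$ whenever the weights of this twist are at least $2$.
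\item Let $\mathcal E$ be an elliptic curve over a CM or totally real field, with potentially good reduction above $p$. The weak Leopoldt conjecture holds for all symmetric powers of $V_p\mathcal E$. Over a totally real field, Jannsen's conjecture holds for all powers $\mathcal E^g$ and all $j>i+1$.
\item If $\chi$ is an algebraic Hecke character of $F$ with all weights at least $2$, then $H^2(G_{F,S},\chi)=0$.
\end{enumerate}
\end{Cor}

The method does not reach $p=2$, general irregular weights, or the second range of Jannsen's conjecture.

The strategy is as follows. We place a hypothetical Selmer class in an off-diagonal block of a reducible conjugate self-dual representation $r$. An Euler characteristic count provides classes in the opposite direction. Together they form a representation into a degeneration of the matrix algebra, and its image spans this degenerate algebra. Spanning is a sufficient substitute for irreducibility, provided that one uses Taylor--Wiles primes at which inertia and Frobenius are related by
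\begin{equation}\label{rel}
\rho(\sigma)=1+s\,\rho(\varphi)
\end{equation}
for a scalar $s$. We conclude that $r$, tensored with an auxiliary representation, potentially occurs on a definite unitary group. The weights of its constituents make this impossible.

The link between Selmer groups and deformations of reducible representations is familiar from \cite{SW,BC,BeK}. We patch with ultrafilters and without residual hypotheses, following Pan \cite{Pan} and Newton--Thorne \cite{NT}; patched Galois groups also appear in \cite{DT}. The use of congruences modulo $p^C$, with $C$ depending only on the image, is due to Thorne \cite{Tho26}, and lifting with a bounded loss of precision is close to \cite{FKP}. The degeneration of Iwahori--Hecke algebras to group algebras is exploited in \cite{CHT,Whi}. We also use Harris's tensor product trick as developed in \cite{BLGGT}. To our knowledge, condition \eqref{rel} and the lifting theory for degenerate algebras are new.

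The article is organized as follows. Section \ref{lift} constructs liftings satisfying \eqref{rel}. Section \ref{deg} introduces degenerate representations and deforms them locally. Section \ref{aut} contains the patching argument and the auxiliary automorphic forms. These are combined in Section \ref{frame} into a general framework (Theorem \ref{main}), which is applied in Section \ref{appl}. A lemma on embedding problems is postponed to the appendix.

\section{Notation}\label{not}
Coefficients lie in a finite extension $E$ of $\Q_p$, with integers $\cO$ and uniformizer $\varpi$, which we enlarge when necessary. Irreducible means absolutely irreducible. We put $d=[F^+:\Q]$, fix a complex conjugation $c\in G_{F^+}$, and write $g^c=cgc$. The cyclotomic character is $\epsilon$, and
\[
\cH=G_{F(\mu_{p^\infty})} .
\]
Decomposition and inertia groups are $G_v$ and $I_v$. Global representations and cocycles are continuous and unramified outside a finite set $S$, which is stable under $c$ and contains the places above $p$. A local condition at $v$ is understood to impose the conjugate condition at $v^c$.

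A representation $r$ of $G_F$ is \emph{unitary} if it carries a non-degenerate symmetric form with $\langle r(g)x,r(g^c)y\rangle=\langle x,y\rangle$. It is \emph{polarizable} if a twist by an algebraic character is unitary. Representations attached to RACSDC forms are polarizable \cite[Theorem 2.1.1, Lemma A.2.5]{BLGGT}. The \emph{weight} of a de Rham representation is
\[
w(V)=-\frac1{\dim V}\Bigl(\sum\HT_\tau(V)+\sum\HT_{\tau c}(V)\Bigr).
\]
It is independent of the embedding $\tau$, since $\det V$ is algebraic. If $V$ is pure, it is the usual weight.

For $v\mid p$, two representations of $G_v$ are \emph{linked} if, on an open subgroup, they are joined by a finite chain of families of crystalline representations of constant weights over reduced connected affinoids. This is compatible with sums, duals and tensor products. Isomorphic potentially crystalline representations are linked, and so are points on one component of a crystalline lifting ring \cite[Theorem 2.3.1]{Con}. From now on \emph{potentially diagonalizable} only means linked to a sum of characters. Two representations of $G_F$ \emph{match} if they are linked above $p$ and have conjugate monodromy operators at all other finite places.

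A finite CM extension of $F$ is \emph{harmless} if it is linearly disjoint from the field cut out by $\epsilon$ and by the finitely many representations under consideration. This is a condition on a finite subextension, by the Frattini argument. Such an extension changes no images and is injective on $H^1_f$. There are solvable harmless extensions with arbitrarily large prescribed completions at finitely many places \cite[Lemma 4.1.2]{CHT}. In particular we can arrange that
\begin{equation}\label{std}
F/F^+\text{ is unramified at all finite places},\qquad 4\mid d,\qquad S\text{ is split over }F^+ .
\end{equation}

For a representation $P$ of $G_{F^+}$ which is crystalline above $p$, let $H^i_f(P)$ be the cohomology of its Selmer complex \cite{FPR}. The group $H^2_f(P)$ is dual to $H^1_f(P^\vee(1))$. There are long exact sequences for extensions which are crystalline above $p$ and split on inertia elsewhere. If $P$ and $P^\vee(1)$ have no invariants, then
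\begin{equation}\label{euler}
h^1_f(P)-h^2_f(P)=\sum_{\tau:F^+\to E}\#\{h\in\HT_\tau(P):h>0\}-\sum_{v\mid\infty}\dim P^{c_v}.
\end{equation}

\section{Liftings with auxiliary ramification}\label{lift}
In Sections \ref{lift}, \ref{deg} and \ref{frame} we assume $\mu_p\subset F$ and fix $\kappa\in\frac12\Z$ with $\kappa>1$.

Let $A$ be a complete Noetherian local flat $\cO$-algebra with finite residue field. Let $\Lambda$ be an $A$-algebra, free of finite rank, with an anti-involution $*$ and a $*$-stable grading by $\kappa\Z$. An element $u\in1+p\Z_p$ acts in degree $e$ by $u^e$. We let $G_F$ act on $\Lambda^\times$ through $\epsilon$, and $c$ by $a\mapsto(a^*)^{-1}$. A \emph{$\Lambda$-representation} is a cocycle $\rho:G_{F^+}\to\Lambda^\times$, and cohomologous cocycles are called conjugate. The restriction of $\rho$ to $\cH$ is a homomorphism. (The grading is non-trivial only in the proof of Theorem \ref{B}.)

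\begin{Def}
A \emph{Taylor--Wiles datum} consists of finitely many elements $h_q\in\cH$ and, for each $\nu\ge1$, of places $q_\nu\notin S$ of $F$ with Frobenius lifts $\varphi_{q,\nu}$. For fixed $\nu$ the $q_\nu$ lie over distinct places of $F^+$, are split over $F^+$, and have norm $\equiv1\bmod p^{2\nu}$. For fixed $q$ the $\varphi_{q,\nu}$ converge to $h_q$ in $G_{F,S}$.
\end{Def}

Any finite family $(h_q)$ extends to a datum, by Chebotarev's theorem. Let $Q_\nu$ be the set of the $q_\nu$ and their conjugates. Let $\sigma_{q,\nu}$ generate a pro-$p$ Sylow subgroup of $I_{q_\nu}$ normalized by $\varphi_{q,\nu}$.

\begin{Prop}\label{newton}
Fix $\Lambda$, an integer $b\ge0$ and $1\ne u\in1+p\Z_p$. There is a constant $C$, independent of $F$ and $S$, with the following property. Suppose that $u\in\epsilon(G_F)$ and that $S$ is split over $F^+$. Let $I\subset A$ be an ideal and $\rho^\flat$ a $\Lambda/p^CI\Lambda$-representation, unramified outside $S$, such that:
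\begin{enumerate}
\item[(a)] $\rho^\flat\bmod p^C$ has finite image, and the $A$-span of $\rho^\flat(\cH)$ in $\Lambda/p^C$ contains $p^b\Lambda/p^C$;
\item[(b)] for $v\in S$, $\rho^\flat|_{G_v}$ is the reduction of a given $\Lambda$-representation $\rho_v$ of $G_v$.
\end{enumerate}
Let $\cH^\circ\subset\cH$ be dense. Then there is a Taylor--Wiles datum with all $h_q\in\cH^\circ$ such that, for each $\nu\ge C$, there is a $\Lambda/p^\nu I\Lambda$-representation $\rho_\nu\equiv\rho^\flat\bmod I$ which is unramified outside $S\cup Q_\nu$, is conjugate to $\rho_v$ at each $v\in S$, and satisfies
\[
\rho_\nu(\sigma_{q,\nu})=1+s_{q,\nu}\,\rho_\nu(\varphi_{q,\nu})\qquad\text{with } s_{q,\nu}\in I .
\]
\end{Prop}

\begin{proof}
Let $f(X)=\prod_e(X-u^e)$, where $e$ runs over the numbers $\pm e_1\pm e_2$ with $e_1,e_2$ degrees occurring in $\Lambda$. Since $-1\notin\kappa\Z$, the number $\beta=f(u^{-1})$ is non-zero. Put
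\[
a=4b+2v_p(\beta),\qquad k=2a+1,\qquad C=4a+1,\qquad J=I/p^kI .
\]
Let $\bar\rho$ be the reduction of $\rho^\flat$ to $\bar\Lambda=\Lambda/p^k$. Give $\Lambda\otimes_AJ$ the adjoint action through $\bar\rho$, and let $M$ be its Pontryagin dual. It is a $\bar\Lambda$-bimodule by $\langle xmy,t\rangle=\langle m,ytx\rangle$.

\medskip\noindent\textbf{Claim.} \emph{If $z\in Z^1(G_{F,S},M(1))$ satisfies $\langle z(h),\bar\rho(h)\otimes J\rangle=0$ for all $h\in\cH$, then $p^az$ is a coboundary.}

Extend $\bar\rho$ and $\delta(h)=z(h)\bar\rho(h)$ linearly to $A[\cH]$. Then $\delta$ is a derivation and $\langle\delta(\cdot),1\otimes J\rangle=0$. If $\bar\rho(x)=0$, then for all $h\in\cH$
\[
\langle\delta(x),\bar\rho(h)\otimes J\rangle=\langle\delta(xh),1\otimes J\rangle=0,
\]
so $p^b\delta(x)=0$ by (a). Thus $p^b\delta$ descends to a derivation $\delta_1$ of the span of $\bar\rho(\cH)$. The formula $\delta_2(x)=p^b\delta_1(p^bx)$ defines a derivation of $\bar\Lambda$ with $\delta_2\circ\bar\rho=p^{3b}\delta$. Hence $p^{3b}z|_{\cH}$ lies in the image of the $G_F$-equivariant map
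\[
\operatorname{Der}_A(\bar\Lambda,M)/(\text{inner derivations})\longrightarrow H^1(\cH,M).
\]
Choose $g$ with $\epsilon(g)=u$. Inner automorphisms of $\bar\Lambda$ act trivially on the source, so $g$ acts on it through the grading and $f(g)$ kills it. On the other hand $z|_{\cH}$ is invariant in $H^1(\cH,M(1))$, so $g$ multiplies it by $u^{-1}$ in $H^1(\cH,M)$. Therefore $\beta p^{3b}z$ is inflated from $H^1(G_F/\cH,M^{\cH}(1))$. The elements of $p^bM^{\cH}$ commute with $\bar\Lambda$, so $p^bf(g)$ kills $M^{\cH}$. In the same way it follows that $p^b\beta$ kills this last cohomology group. This proves the claim.

\medskip
By (a), $\bar\rho$ and all cocycles $G_{F,S}\to M(1)$ factor through a single finite quotient of $G_{F,S}$. Choose $h_q\in\cH^\circ$ representing all elements of the image of $\cH$ in this quotient, and choose the $\varphi_{q,\nu}$ with the same images. Fix $\nu$ and drop it from the notation.

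Let $L_q\subset H^1(G_q,\Lambda\otimes J)$ consist of the classes of cocycles whose value at $\sigma_q$ lies in $\bar\rho(\varphi_q)\otimes J$. It contains the unramified classes. Its annihilator consists of unramified classes $z$ with $\langle z(\varphi_q),\bar\rho(\varphi_q)\otimes J\rangle=0$. Apply Poitou--Tate duality over $F^+$, passing to the limit over finite quotients of $J$. The claim shows that $p^a$ kills
\begin{enumerate}
\item[(i)] the locally trivial classes in $H^2(G_{F^+,S\cup Q},\Lambda\otimes J)$;
\item[(ii)] the cokernel of $H^1(G_{F^+,S\cup Q},\Lambda\otimes J)\to\bigoplus_{v\in S}H^1(G_v,\Lambda\otimes J)\oplus\bigoplus_qH^1(G_q,\Lambda\otimes J)/L_q$.
\end{enumerate}

We construct solutions $\rho$ modulo $p^mI$ by induction on $m$, for $C\le m\le\nu$, keeping $\rho\equiv\rho^\flat$ and $s_q\equiv0$ modulo $p^kI$. For $m=C$ take $\rho^\flat$. Suppose that $\rho$ is given and $m<\nu$. Locally it has lifts of the required form modulo $p^{m+k}I$. At $v\in S$ use a conjugate of $\rho_v$. At $q$ lift $\rho(\varphi_q)$ and $s_q$ arbitrarily and define the image of $\sigma_q$ by \eqref{rel}; the tame relation holds because the norm of $q$ is $1$ modulo $p^{2\nu}$.

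For $i\ge k$ the ideal $p^iI\Lambda/p^{i+k}I\Lambda$ has square zero and is identified with $\Lambda\otimes J$. Under these identifications, the natural map from index $i$ to index $i-a$ is multiplication by $p^a$. The obstruction to lifting $\rho$ modulo $p^{m+k}I$ is locally trivial. By (i), $\rho\bmod p^{m-a}I$ therefore lifts to some $\rho'$ modulo $p^{m+a+1}I$.

The differences between $\rho'$ and the local lifts are classes in the target of (ii). Now regard $\rho'\bmod p^{m+1}I$ as a lift of $\rho\bmod p^{m-2a}I$. This multiplies the differences by $p^a$. By (ii), after changing $\rho'$ by a global cocycle they vanish at $S$ and lie in $L_q$ at $q$. A class in $L_q$ only changes $\rho(\varphi_q)$ and $s_q$, and it preserves \eqref{rel} because $s_qJ=0$. As $m-2a\ge k$, this completes the induction.
\end{proof}

\section{Degenerate representations and local conditions}\label{deg}
Let $V$ be an $E$-vector space of dimension $N$ with a non-degenerate symmetric form, and let $*$ be the adjoint. Fix a grading $V=\bigoplus_{e\in\kappa\Z}V_e$ for which the form pairs $V_e$ only with $V_{-e}$, and let $\lambda(u)$ act on $V_e$ by $u^e$. This makes $\End V$ a graded algebra with involution. Unitary representations $r$ on $V$ correspond to $\End V$-representations $\rho_r$ with $\rho_r(c)=1$, by
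\begin{equation}\label{untwist}
r(g)=\rho_r(g)\lambda(\epsilon(g))\qquad(g\in G_F).
\end{equation}
Consider a filtration $\Fil_0\subset\dots\subset\Fil_l=\End V$ by $*$-stable graded subspaces, with $\Fil_i\Fil_j\subset\Fil_{i+j}$, such that $\Fil_0$ is a semisimple subalgebra commuting with $\lambda$. Its associated graded algebra is $\gr=\Fil_0\oplus\fn$, where $\fn=\bigoplus_{j>0}\gr_j$.

\begin{Def}
A \emph{degenerate representation} $(r,\xi)$ consists of such a filtration, a unitary $r$ with $\rho_r$ valued in $\Fil_0$, and a cocycle $\xi:G_{F^+}\to1+\fn$. Here $G_F$ acts by conjugation through $r$, and $c$ acts by $a\mapsto(a^*)^{-1}$. Thus $\rho_0=\xi\rho_r$ is a $\gr$-representation. We call $(r,\xi)$
\begin{itemize}
\item \emph{full} if $\rho_0(\cH)$ spans $\gr$;
\item \emph{Selmer} if $\xi$ is trivial in $H^1(I_v,1+\fn)$ for $v\nmid p$, and in $H^1(G_v,1+\fn\otimes B_{\mathrm{cris}})$ for $v\mid p$.
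\end{itemize}
\end{Def}

A local cocycle which is trivial over $B_{\mathrm{cris}}$ is called crystalline. The next lemma is a form of the smoothness of local Selmer varieties, cf.\ \cite{Kim}.

\begin{Lem}\label{cris}
Let $v\mid p$ and let $B$ be a finite-dimensional $E$-algebra with a crystalline action of $G_v$ by automorphisms. Let $\mathfrak a\subset\fn$ be stable nilpotent ideals. Every crystalline cocycle with values in $1+\fn/\mathfrak a$ lifts to a crystalline cocycle with values in $1+\fn$.
\end{Lem}

\begin{proof}
For a cocycle $\xi$ in $1+\fn$, let $B_\xi$ be the right module $B$ with action $x\mapsto\xi(g)g(x)$. It is crystalline if and only if $\xi$ is. In that case $D_{\mathrm{cris}}(B_\xi)$ is free over $D_{\mathrm{cris}}(B)$ on any lift $e$ of $1\in D_{\mathrm{cris}}(B/\fn)$. Frobenius sends $e$ to $ea$ with $a\in1+D_{\mathrm{cris}}(\fn)$. By strictness there is $b\in1+D_{\mathrm{dR}}(\fn)$ such that the Hodge filtration is $eb$ times that of $D_{\mathrm{dR}}(B)$.

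Conversely, any pair $(a,b)$ defines a filtered $\varphi$-module. Its $\fn$-adic graded pieces are those of $D_{\mathrm{cris}}(B)$, so it is weakly admissible, and hence admissible \cite{CF}. The associated representation is a right $B$-module, free of rank one by Nakayama's lemma, and so has the form $B_\xi$. Apply this description to $B/\mathfrak a$ and lift $a$ and $b$.
\end{proof}

Fix an $r$-stable self-dual graded lattice $\cO^N\subset V$ and form the Rees algebra
\begin{equation}\label{rees}
\Lambda=\sum_jT^j\bigl(\Fil_j\cap M_N(\cO)\bigr)[[T]]\ \subset\ M_N(\cO[[T]]).
\end{equation}
It is free over $\cO[[T]]$. After inverting $p$, its fibre is $\gr$ at $T=0$ and $\End V$ elsewhere. We regard $\rho_r$ as a constant $\Lambda$-representation.

\begin{Prop}\label{local}
Let $(r,\xi)$ be Selmer, let $r'$ be a unitary representation on $V$ which matches $r$, and let $S$ be split over $F^+$. Suppose that $\rho_0$ has values in $\Lambda/T$ and $\rho_{r'}$ in $\Lambda/(T-t_1)$, where $0\ne t_1\in\varpi\cO$. After enlarging $\cO$, there exist
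\begin{itemize}
\item a complete Noetherian local $\cO$-flat domain $A$ over $\cO[[T]]$, with $\cO$-points $x_0,x_1$ above $T=0,t_1$;
\item for each $v\in S$, a $\Lambda\otimes A$-representation $\rho_v$ of an open subgroup of $G_v$, which specializes to $\rho_0$ at $x_0$ and to $\rho_{r'}$ at $x_1$.
\end{itemize}
For every $C$, the reduction $\rho_v\bmod p^C$ is trivial on an open subgroup. For $v\mid p$, the representation $\rho_v\lambda(\epsilon)$ is crystalline over the Artinian quotients of $A[1/p]$ at $x_1$.
\end{Prop}

\begin{proof}
We first construct, for each $v\in S$, a rigid space $\cY_v$ over the open $T$-disc.

Let $v\nmid p$. On a small open subgroup, a $p$-adic representation of $G_v$ factors through a two-dimensional Lie group and is the exponential of a pair $(\Psi,\mathsf N)$ with $[\Psi,\mathsf N]=\mathsf N$. Take the pair attached to $r$. Let $\cY_v$ parametrize triples $(T,g,Z)$, where $g$ is a unit of the fibre of $\Lambda[1/p]$ at $T$ and $Z$ is an element of this fibre commuting with $\mathsf N$. To such a triple attach the pair $g(\Psi+Z,\mathsf N)g^{-1}$. As $\mathsf N$ lies in an $\mathfrak{sl}_2$-triple of $\Fil_0$, the filtration splits equivariantly for $\ad\mathsf N$. So the centralizers form a vector bundle, and $\cY_v$ is smooth over the disc, with connected fibres and the section $(T,1,0)$. It has a point giving $\rho_0$ by the Selmer condition, and one giving $\rho_{r'}$ because $r$ and $r'$ match.

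Let $v\mid p$. Join $\rho_0$ to $\rho_{r'}$ by three paths. First, at $T=0$, multiply the component of $\xi$ in $\gr_j$ by $z^j$, for $|z|\le1$. Second, take the constant family $\rho_r$ for $|T|\le|t_1|$. Third, at $T=t_1$, take a chain which links $r$ to $r'$. Shrink $G_v$ so that all these families are crystalline and trivial modulo $\varpi\Lambda$. In the generic fibre of the lifting space of the trivial $\Lambda/(\varpi,T)$-representation, let $\cY_v$ be the locus where $\Lambda$, with the action $x\mapsto\rho(g)g(x)\rho_r(g)^{-1}$, is crystalline with weights in a fixed large interval. This is a closed subspace which represents the condition on Artinian $E$-algebras \cite[Corollary 2.6.2]{Kis}. It is smooth over the disc along the paths: for $T\ne0$ by \cite[Theorem 3.3.8]{Kis}, and for $T=0$ by Lemma \ref{cris}, applied to $\Lambda$ over Artinian local $E[T]$-algebras.

Let $\cY$ be the fibre product of the $\cY_v$ over the disc. We have shown that the points given by $\rho_0$ and $\rho_{r'}$ lie in one connected component of its smooth locus. Hence they lie in a connected quasi-compact smooth open subspace, which is geometrically connected as it has a rational point.

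The space $\cY$ is cut out, in the product of an open polydisc (coordinates $z$) and an affine space (coordinates $w$), by equations in $\cO[[z]][w]$. After a ramified extension of $\cO$ and for large $j$, our subspace lies in the region $|z|<|\varpi|$, $|w|<|p|^{-j}$. This region is the generic fibre of a complete Noetherian local ring. Distinct irreducible components of its spectrum are disjoint on the smooth locus, so both points lie on one component. Let $A$ be the corresponding domain.

For $v\nmid p$, the elements $g^{\pm1}$ and $Z$ have bounded denominators over $A$. The exponential is therefore integral, and trivial modulo $p^C$, on small open subgroups. For $v\mid p$ we have $\rho_v\equiv1\bmod\varpi$. On the subgroup where $\epsilon\equiv1\bmod p^C$, the reduction $\rho_v\bmod p^C$ is a homomorphism from a topologically finitely generated group to a nilpotent group of finite exponent. So its image is finite.
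\end{proof}

\section{Automorphic forms on definite unitary groups}\label{aut}
\subsection{Recollections}
Assume \eqref{std}. Let $G/F^+$ be the definite unitary group in $N$ variables which is quasi-split at all finite places. Let $\cS(U,\cO)$ be the module of automorphic forms of a fixed weight and level $U$. We take $U$ hyperspecial above $p$ and outside $S$, and so small that all arithmetic stabilizers are trivial.

We twist the Galois representations of eigenforms by a fixed algebraic character $\theta$ with $\theta\theta^c=\epsilon^{N-1}$, which makes them conjugate self-dual. After a harmless extension, $\theta$ is crystalline above $p$ and unramified outside $S$. A unitary representation is called \emph{cuspidal} if it arises in this way from a RACSDC representation. We use the following facts.
\begin{enumerate}
\item[(A1)] The Galois representation of an eigenform is crystalline above $p$, with Hodge--Tate weights determined by the weight of the form. At split places not above $p$ it satisfies local-global compatibility up to semisimplification. Cuspidal representations satisfy full compatibility at all finite places and are pure there \cite{Gue,Car12,Car14}.
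\item[(A2)] The irreducible constituents of the Galois representation of an eigenform are pure. If the weight $w\ge2$ occurs, then so does $w-2$. Indeed, the base change is a sum of conjugate self-dual discrete representations \cite[Corollaire 5.3]{Lab}, and by \cite{MW} and purity each of them contributes a string of weights $k-1,k-3,\dots,1-k$.
\item[(A3)] A cuspidal representation which is crystalline above $p$ and unramified outside $S$ occurs in some $\cS(U,E)$, provided $S$ contains a place not above $p$ \cite[Th\'eor\`eme 5.4]{Lab}.
\item[(A4)] If $r$ is cuspidal and irreducible on $\cH$, then $H^1_f(F^+,\ad r)=0$ \cite[Theorem A]{Tho22}.
\end{enumerate}

\subsection{An automorphy lifting theorem}
\begin{Prop}\label{patch}
Let $A$ be a complete Noetherian local $\cO$-flat domain with $\cO$-points $x_0,x_1$. Fix $r_0,r_1:G_{F,S}\to\GL_N(\cO)$ and a Taylor--Wiles datum. Suppose that for large $\nu$ there are representations $\rho_\nu:G_{F,S\cup Q_\nu}\to\GL_N(A/p^\nu)$ such that:
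\begin{enumerate}
\item[(a)] $\rho_\nu^c\cong\rho_\nu^\vee$, and $x_i\circ\rho_\nu=r_i\bmod p^\nu$ for $i=0,1$;
\item[(b)] $\rho_\nu(\sigma_{q,\nu})=1+s_{q,\nu}\rho_\nu(\varphi_{q,\nu})$, with $s_{q,\nu}\in\ker x_0\cap\ker x_1$;
\item[(c)] for $v\mid p$, $\rho_\nu|_{G_v}$ is conjugate to the reduction of a fixed representation over $A$, which is crystalline over the Artinian quotients of $A[1/p]$ at $x_1$.
\end{enumerate}
Suppose that $r_1$ is cuspidal, occurs in $\cS(U,E)$ and is irreducible on $\cH$, and that each $r_1(h_q)$ has distinct eigenvalues. Then the semisimplification of $r_0$ occurs in $\cS(U,\overline E)$.
\end{Prop}

\begin{proof}
Fix a non-principal ultrafilter on the indices $\nu$; limits and ultraproducts refer to it. The group $\Gamma=\prod_\nu G_{F,S\cup Q_\nu}$ maps to $G_{F,S}$ by taking limits. It contains elements $\varphi_q,\sigma_q$ and receives each $G_v$ diagonally. By compactness the $\rho_\nu$ have a limit $\rho_A:\Gamma\to\GL_N(A)$. The limits of the $s_{q,\nu}$ make $A$ an algebra over the power series ring $R=\cO[[(s_q)_q]]$.

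\medskip\noindent\emph{Step 1: the patched module.}
Let $U_0(\nu)\subset U$ have Iwahori level at the $q_\nu$, and let $U_1(\nu)$ be the kernel of its natural map onto $\prod_q(\Z/p^\nu)^N$. Then $\cS(U_1(\nu),\cO)$ is free over the group ring of this quotient, with coinvariants $\cS(U_0(\nu),\cO)$.

The Hecke algebra at $q_\nu$ has a basis $T_w$ indexed by $(\Z\times\Z/p^\nu)^N\rtimes S_N$. It is presented by braid relations and by quadratic relations $T_w^2=\mathbf Nq_\nu+c_wT_w$, where $c_w$ is a sum over the multiplicative group of the residue field \cite{Vig}. At our level $c_w$ is divisible by $(\mathbf Nq_\nu-1)/p^\nu$. Modulo $p^\nu$ the Hecke algebra is therefore the group algebra.

Let $X_{q,j}$ and $D_{q,j}$ be the translations in the $j$-th coordinate which correspond to $\varphi_{q,\nu}$ and $\sigma_{q,\nu}$. Modulo $p^\nu$ they are Bernstein's elements, whose symmetric functions are central and act on a subquotient of a principal series through the inducing characters. Absorb the unit $\theta(\varphi_{q,\nu})$ into $X_{q,j}$. By (A1), the Hecke-valued pseudocharacter $t_\nu$ satisfies
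\begin{equation}\label{lgc}
t_\nu(\varphi_{q,\nu}^a\sigma_{q,\nu}^b)\equiv\sum_jX_{q,j}^aD_{q,j}^b\pmod{p^\nu}.
\end{equation}

Put $Y_{q,j}=D_{q,j}-1$. Let $P$ and $\widetilde P$ be the inverse limits over $k$ of the ultraproducts of $\cS(U_0(\nu),\cO)/p^k$ and of $\cS(U_1(\nu),\cO)/(p,Y)^k$. The module $P$ is torsion-free, possibly of infinite rank, and a choice of bases at each level gives $\widetilde P\cong P[[Y]]$. The group $W=\prod_qS_N$ acts on both. On $P$, the operator $e=\sum_{w\in W}w$ is the trace to the saturated submodule $\cS(U,\cO)$, on which $W$ acts trivially. Hence $P^W=\cS(U,\cO)$.

The operators $Z_{q,j}=Y_{q,j}-s_qX_{q,j}$ on $\widetilde P[[s]]$ commute and are permuted by $W$. The evaluation map $P[[Z,s]]\to\widetilde P[[s]]$ is bijective, because on the $(Y,s)$-adic graded modules it is a unipotent substitution. Therefore
\[
M'=\widetilde P[[s]]\Big/\sum_{q,j}Z_{q,j}\widetilde P[[s]]\ \cong\ P[[s]] .
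\]
The group $W$ acts $R$-linearly on $M'$, and modulo $(s)$ this is its action on $P$. Put $M=(M')^W$.

The lowest-order term of a non-zero element of $M$ has coefficients in $P^W$, where $e$ is injective. Applying $e$ to coefficients thus embeds $M$ in $\cS(U,\cO)[[s]]$. So \emph{$M$ is a finite torsion-free $R$-module}. Taking invariants is exact after inverting $p$, so
\begin{equation}\label{control}
M[1/p]/(s)=\cS(U,E).
\end{equation}
The $t_\nu$ commute with the operators above. They define a pseudocharacter $t:\Gamma\to\T$, where $\T\subset\End_R(M)$ is the commutative $R$-algebra generated by its values. This algebra is finite and torsion-free over $R$. We have $t(g^c)=t(g^{-1})$, and \eqref{lgc} gives
\begin{equation}\label{trrel}
t\bigl(\varphi_q^a(\sigma_q-1-s_q\varphi_q)\bigr)=0\qquad\text{for all }a.
\end{equation}

\medskip\noindent\emph{Step 2: the representation over $\T$.}
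By \eqref{control}, $r_1$ defines an $E$-point of $\T$. Let $\widehat\T$, $\widehat A$, $\widehat R$ be the completed local rings at this point, at $x_1$, and at $s=0$. Put $B=\widehat\T\otimes_{\widehat R}\widehat A$, a complete local ring with maximal ideal $\mathfrak m$ and residue field $E$. Since $r_1$ is irreducible, $t$ is the trace of a deformation $\rho_\T$ of $r_1$ over each $B/\mathfrak m^k$, unique up to conjugation \cite{Rou}.

Call a function from $\Gamma$ to a finite-dimensional $E$-vector space \emph{internal} if it takes values in a lattice and, modulo each power of $p$, has the form $(g_\nu)\mapsto\lim f_\nu(g_\nu)$ with continuous $f_\nu$. The matrix coefficients of $\rho_\T$ are linear combinations of functions $g\mapsto t(g\gamma)$. By the Artin--Rees lemma, their $E$-linear coordinates are finite $E$-linear combinations of coefficients of the power series $e(t(g\gamma)m)$, with $\gamma\in\Gamma$ and $m\in M$. Modulo any power of $(p,s)$, all constructions of Step 1 are ultraproducts of constructions at level $\nu$. So $\rho_\T$ is internal. In particular it preserves a lattice $\mathcal L$, and its action on $\mathcal L/p^i$ is the limit of continuous actions of the groups $G_{F,S\cup Q_\nu}$. This has two consequences.

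First, $\rho_\T$ is crystalline at $v\mid p$. Let $\mathfrak I_v\subset\cO[[G_v]]$ be the common annihilator of all crystalline representations with weights in the interval given by (A1). Then $t_\nu(\mathfrak I_v\gamma)=0$ for all $\gamma$. There are only finitely many continuous actions of $G_v$ on $\mathcal L/p^i$, so the limit action is attained for almost all $\nu$. Hence $\mathfrak I_v$ kills $\mathcal L$. Each $\mathcal L/p^i$ is then a subquotient of a crystalline lattice with bounded weights, and $\mathcal L[1/p]$ is crystalline by Liu's theorem \cite{Liu}.

Second, $\rho_\T(\sigma_q)$ and $\rho_\T(\varphi_q)$ commute, because $\sigma_{q,\nu}$ acts on $\mathcal L/p^i$ with bounded $p$-power order. As $r_1(h_q)$ has distinct eigenvalues, the centralizer of $\rho_\T(\varphi_q)$ is the \'etale algebra which it generates. So \eqref{trrel} gives $\rho_\T(\sigma_q)=1+s_q\rho_\T(\varphi_q)$.

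\medskip\noindent\emph{Step 3: rigidity.}
We show by induction that $\rho_\T$ and $\rho_A$ are conjugate over every $B/\mathfrak m^k$. Suppose that they agree modulo $\mathfrak m^k$. Their difference modulo $\mathfrak m^{k+1}$ is an internal cocycle $z$ with values in $\ad r_1\otimes\mathfrak m^k/\mathfrak m^{k+1}$. Both representations satisfy \eqref{rel} with the same $s_q\in\mathfrak m$, so $z(\sigma_q)=0$. By conjugate self-duality also $z(\sigma_q^c)=0$. Modulo each power of $p$, the cocycle $z$ is thus a limit of cocycles of $G_{F,S}$. These form a finite set, so $z$ comes from $G_{F,S}$.

Both traces satisfy $t(g^c)=t(g^{-1})$, which says that the class of $z$ lies in $H^1(F^+,\ad r_1)\otimes\mathfrak m^k/\mathfrak m^{k+1}$. It satisfies the Bloch--Kato condition above $p$, since both representations are crystalline. At the other places $H^1=H^1_f$, by purity. By (A4) the class vanishes.

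\medskip\noindent\emph{Step 4: conclusion.}
Let $A'$ be the quotient of $\T\otimes_RA$ by the elements $t(g)-\tr\rho_A(g)$. It is finite over $A$, and by Step 3 it maps to $B$. Since $\widehat\T$ is finite and torsion-free over $\widehat R$, the map $\operatorname{Spec}B\to\operatorname{Spec}\widehat A$ is surjective. So the image of $\operatorname{Spec}A'$ in $\operatorname{Spec}A$ contains the generic point. It is closed, and hence contains $x_0$. This gives a point of $\T[1/p]$ with $s=0$ and trace $\tr r_0$. As $M$ is a faithful finite $\T$-module, this point occurs in \eqref{control}.
\end{proof}

\subsection{Auxiliary forms}
We freely pass to harmless extensions. Call a RACSDC representation \emph{special} if it has weight $0$ and is an unramified twist of the Steinberg representation at every place above $p$. A special representation is ordinary \cite{Ger}. Its Galois representation is irreducible on every open subgroup, being semisimple and locally indecomposable there.

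\begin{Lem}\label{hida}
Let $\pi$ be special of rank $N\ge2$, and fix regular weights with $\HT_{\tau c}=-\HT_\tau$. There is a cuspidal unitary $X$ with these weights which is ordinary and potentially crystalline above $p$, and whose image has Zariski closure containing $\SL_N$. Away from $p$ it has the same monodromy operators as $\pi$, up to conjugacy. Its semisimplified reduction is a twist of that of $\pi$.
\end{Lem}

\begin{proof}
Take an irreducible Hida family through $\pi$ \cite[\S2]{Ger}. It is finite and surjective over a component of weight space. For any fixed regular weight, consider its points of that weight whose nebentypus has pairwise distinct components at each place above $p$. These are classical and Zariski dense. They are ordinary, and potentially crystalline because their inertial characters are distinct. Purity forces all irreducible classical points to have the same monodromy types away from $p$ \cite{Saha}. It remains to control the image.

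That a given set of group elements spans a matrix algebra is a Zariski open condition, expressed by Gram determinants of traces. At $\pi$ the elements $g^{N!}$ span $M_N$. So they do at some classical point whose weights $h_i$, at one embedding, have pairwise distinct differences $h_i-h_j$ ($i\ne j$). Let $\mathfrak g$ be the Lie algebra of the monodromy group there. It contains the Sen operator, so its constituents are distinct. Each constituent is preserved by all $g^{N!}$, so $\mathfrak g$ is irreducible. Decomposing under the Sen operator shows that $\mathfrak g$ is spanned by diagonal matrices and root vectors. Irreducibility then gives $\mathfrak g\supset\mathfrak{sl}_N$.

Thus $\ad^0$ is irreducible on a non-empty open subset of the family. Choose $X$ of the required weight in it. The Lie algebra of its projective image is non-zero by regularity and is Galois stable, so it is $\mathfrak{sl}_N$.
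\end{proof}

\begin{Lem}\label{types}
Let Jordan types be given at finitely many split places not above $p$. There is a special $\pi$ whose monodromy operators have these types, and vanish at all other places not above $p$.
\end{Lem}

\begin{proof}
Add the places above $p$, with the Steinberg type, and let $K$ be the product of the groups $\GL_N(\cO_{F_v})$ at all these places. Choose a further split place of large residue characteristic. Consider the forms of weight $0$ on $G$ which transform under its pro-unipotent Iwahori subgroup by an affine generic character, have arbitrary level at $K$, and are unramified elsewhere. They are supercuspidal at the auxiliary place \cite{GR}, so their base changes are cuspidal and tempered. The arithmetic stabilizers are trivial, so this space is $C^\infty(K)^h$ for some $h>0$.

The restriction to $K$ of a tempered Iwahori-spherical representation $\pi_\mu$ depends only on its tuple $\mu$ of Jordan types. Let $m_\mu$ be the total multiplicity of type $\mu$ in our space, and $p_\mu>0$ its Plancherel mass. For each Iwahori-spherical $K$-type $\sigma$ we have
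\[
\sum_\mu m_\mu[\pi_\mu:\sigma]=h\dim\sigma=h\sum_\mu p_\mu[\pi_\mu:\sigma].
\]
The matrix $[\pi_\mu:\sigma]$ is a tensor product of Kostka matrices, hence invertible. So $m_\mu=hp_\mu>0$.
\end{proof}

\begin{Prop}\label{seed}
Let $r$ be unitary, regular and potentially diagonalizable, of rank $N\ge2$. After a harmless extension there are unitary representations $Y$ and $r'$ such that:
\begin{enumerate}
\item $Y=Y_1\otimes X$ has weight $0$, the factors have ranks $N$ and $D>N$, and the Zariski closure of the image of $\cH$ in $Y_1\oplus X$ contains $\SL_N\times\SL_D$;
\item $r'$ belongs to a pure regular compatible system of unitary representations, is irreducible on $\cH$, and has distinct eigenvalues on a dense subset of $\cH$;
\item $r\otimes Y$ and $r'$ match and have isomorphic semisimplified reductions.
\end{enumerate}
\end{Prop}

\begin{proof}
Lemmas \ref{hida} and \ref{types} give $Y_1$ and $Y_3$ of rank $N$, such that away from $p$ the first has zero monodromy and the second has the monodromy types of $r$. Give both the same Hodge--Tate weights, with gaps exceeding all differences of weights of $r$. Above $p$ they are linked: each is linked to the sum of its diagonal characters, and characters with equal weights are linked by unramified twists.

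After a harmless extension, $r$ is linked at each $v\mid p$ to a sum of characters $\chi_{v,1},\dots,\chi_{v,N}$ of $G_v$, and there are $N$ places above $p$, no two conjugate, with identical local data. Choose a harmless cyclic extension of degree $N$ coming from $F^+$ and split above $p$. It has a unitary algebraic character $\vartheta$ whose weights at the $N$ places above each $v$ are those of the $\chi_{v,i}$, in any prescribed order \cite[Lemma A.2.5]{BLGGT}. Then $Y_2=\Ind\vartheta$ is linked to $r$ above $p$ and has zero monodromy elsewhere.

At the $N$ identical places use the identity order and the $N-1$ adjacent transpositions. Suppose that a product $\prod\vartheta_i^{a_i}$ of the conjugates of $\vartheta$ has finite order over the cyclotomic tower. Being unitary, it then has finite order, and comparing its weights at these places gives $a_i=a_{i+1}$ for all $i$. So the Zariski closure of $Y_2(\cH)$ contains the diagonal torus of $\SL_N$. It follows that $Y_2$ is irreducible on $\cH$, and that every component of this closure contains elements with distinct eigenvalues.

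Let $F_1/F^+$ be a finite Galois extension which trivializes the semisimplified reductions of $\epsilon$, $r\otimes Y_1$ and $Y_2\otimes Y_3$. Let $\mathcal R$ be a multiple of the regular representation of its Galois group over $\overline{\mathbb F}_p$, with $D=2\dim\mathcal R>N$. By \cite[Theorem 3.1.2]{BLGGT}, any representation $G_{F^+}\to\mathrm{GSp}_D(\overline{\mathbb F}_p)$ with multiplier $\epsilon^{1-D}$ comes from a self-dual cusp form of weight $0$ over a totally real extension, which can be taken disjoint from any given finite extension. No irreducibility is required, and the form constructed in the proof is Steinberg above $p$. Apply this to $\mathcal R\oplus\mathcal R^\vee\epsilon^{1-D}$, and then apply Lemma \ref{hida}. We get $X$ of rank $D$, with very widely spaced weights, whose semisimplified reduction is a twist of that of $\mathcal R^2$.

Put $r'=Y_2\otimes Y_3\otimes X$. It is regular, and it matches $r\otimes Y_1\otimes X$. The tensor product of $\mathcal R$ with a representation of $\mathrm{Gal}(F_1/F)$ depends only on the dimension of the latter, which gives 3. The statements about images follow from Goursat's lemma, since $D\ne N$ and $Y_2$ is potentially abelian.
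\end{proof}

\section{A general framework for the vanishing of Selmer groups}\label{frame}
\begin{Thm}\label{main}
Let $(r,\xi)$ be a full Selmer degenerate representation, with $r$ reducible, regular and potentially diagonalizable. If $r$ has an irreducible constituent of weight $w\ge2$, then it has one of weight $w-2$.
\end{Thm}

\begin{proof}
\emph{Step 1: tensoring.}
Take $Y$ and $r'$ from Proposition \ref{seed}. The constituents of $r$ have dimension less than $N$, so the monodromy group of $\rho_0|_{\cH}$ has no simple factor $\mathfrak{sl}_N$ or $\mathfrak{sl}_D$. By Goursat's lemma, $(r\otimes Y,\xi\otimes1)$ is full for the filtration $\Fil_j\otimes\End Y$. For the same reason, tensoring with $Y$ keeps the constituents of $r$ irreducible, and it does not change their weights. So we may replace $r$ by $r\otimes Y$. Now $r$ and $r'$ match and have the same semisimplified reduction. By (A2) it suffices to show that $r$ occurs on a definite unitary group after a harmless extension. We may assume that $S$ is split and contains a place not above $p$.

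\medskip\noindent\emph{Step 2: lattices.}
After enlarging $E$, a unitary representation has a stable self-dual lattice with semisimple reduction. Indeed, take any stable self-dual lattice and a maximal stable isotropic flag in its reduction, and conjugate by the value of a corresponding cocharacter at a high root of $\varpi$. For $r$ we treat $V_0$ and each pair $V_{\pm e}$ separately, so that the lattice is graded. As $p\ne2$, isomorphic semisimple unitary representations over $\overline{\mathbb F}_p$ are isometric. So we can put $r$ and $r'$ on the same quadratic lattice, with $r\equiv r'$ modulo a uniformizer $\varpi_1$.

Let $\Lambda$ be the algebra \eqref{rees}. Multiplying $\gr_j$ by $p^{ij}$ for large $i$, we may assume $\xi\equiv1\bmod p$ in $\Lambda/T$. Enlarge $\cO$ and choose $t_1\in\varpi\cO$ with $t_1^{l+2}\mid\varpi_1$, where $l$ is the length of the filtration. Then $\rho_0$ and $\rho_{r'}$ are congruent to $\rho_r$ modulo $t_1^2$, in $\Lambda/T$ and $\Lambda/(T-t_1)$ respectively. They glue to a representation $\rho^{\mathrm{end}}$ in $\Lambda/T(T-t_1)$, congruent to $\rho_r$ modulo $t_1$.

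Both $\rho_0(\cH)$ and $r'(\cH)$ span their algebras, and $\gr$ has no quotient isomorphic to $\End V$. So the $\cO$-span of $\rho^{\mathrm{end}}(\cH)$ contains $p^{b-1}$ times $\Lambda/T(T-t_1)$, for some $b$. Fix $u\in\epsilon(G_F)$ with $u\ne1$. Take $A,x_0,x_1,\rho_v$ from Proposition \ref{local}, and put $I=\ker x_0\cap\ker x_1$. Let $C$ be the constant of Proposition \ref{newton} for $(\Lambda\otimes A,b,u)$. None of these choices is affected by further harmless extensions.

\medskip\noindent\emph{Step 3: an approximate family.}
The action of $G_{F^+}$ on $(\Lambda/p^C)^\times$ factors through a finite quotient $\Theta$. The elements of $(\Lambda/p^C)^\times\rtimes\Theta$ which are congruent modulo $t_1$ to some $(\rho_r(g),g)$ form an extension of a finite group by a nilpotent group of $p$-power exponent. This group is locally finite. In it, choose lifts of the finitely many elements $(\rho^{\mathrm{end}}(g),g)\bmod p^C$. Let $\Delta$ be the finite subgroup generated by these lifts and by the elements
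\begin{equation}\label{gens}
1+t_1T(T-t_1)e_i,\qquad (e_i)\text{ a basis of }\Lambda .
\end{equation}
By Lemma A, after a harmless extension $\rho^{\mathrm{end}}\bmod p^C$ lifts to a homomorphism into $\Delta$ under which the image of $\cH$ contains the elements \eqref{gens}. This is a $\Lambda/p^C$-representation with finite image. The span of the image of $\cH$ contains $t_1T(T-t_1)\Lambda$, and therefore contains $p^b\Lambda$.

Since $A/I$ is flat, $p^CA\cap I=p^CI$. So this representation and $\rho^{\mathrm{end}}$ glue to a representation $\rho^\flat$ over $A/p^CI$.

By \cite[Theorem 2.1]{PT}, a pure regular odd polarized compatible system becomes a sum of cuspidal ones over a CM extension which is disjoint from any given finite extension. As $r'$ is irreducible, it becomes cuspidal after a harmless extension. After a further solvable one, we have \eqref{std}, the representation $\rho^\flat$ is unramified outside $S$, each $\rho_v$ is defined on the whole decomposition group, and $\epsilon$, $\rho_v$ and $\rho^\flat$ are trivial modulo $p^C$ on it. Here $\rho_v$ is transported to a conjugate $\gamma G_v\gamma^{-1}$ by a lift of $\rho^{\mathrm{end}}(\gamma)$. Now $\rho_v$ and $\rho^\flat|_{G_v}$ agree modulo $p^C$ and modulo $I$, hence modulo $p^CI$.

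\medskip\noindent\emph{Step 4: lifting.}
Apply Proposition \ref{newton}, taking for $\cH^\circ$ the set where $r'$ has distinct eigenvalues. Map the resulting $\rho_\nu$ to $M_N(A/p^\nu)$ and multiply by $\lambda(\epsilon)$ as in \eqref{untwist}. These representations specialize to $r$ at $x_0$ and to $r'$ at $x_1$. By (A3) all hypotheses of Proposition \ref{patch} hold. So $r$ occurs in $\cS(U,\overline E)$.
\end{proof}

\section{Vanishing of $H^2$ for regular representations}\label{appl}
We will construct, from a non-zero Selmer class, a degenerate representation which contradicts Theorem \ref{main}. Fullness is checked as follows.

\begin{Lem}\label{full}
Suppose that $r(\cH)$ spans $\Fil_0$, and that $\fn/\fn^2$ is a sum of pairwise non-isomorphic simple graded $\Fil_0$-bimodules $P_j$ with $P_j^{\cH}=0$. If the image of $\xi$ in each $H^1(F,P_j)$ is non-zero, then $(r,\xi)$ is full.
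\end{Lem}

\begin{proof}
It suffices to work modulo $\fn^2$. The span of $\rho_0(\cH)$ surjects onto $\Fil_0$ and is stable under $G_F$. So its intersection with $\fn/\fn^2$ is a sub-bimodule stable under $\lambda$, hence a sum of some of the $P_j$. If $P_j$ is missing, the image of the span in $\Fil_0\oplus P_j$ is the graph of a derivation. This derivation is inner, so the class of $\xi$ in $H^1(\cH,P_j)$ vanishes. But restriction to $\cH$ is injective, because $P_j^{\cH}=0$.
\end{proof}

We also use Soul\'e's theorem \cite{Sou}: for every number field $K$ and $j\ge2$ one has $H^2(G_{K,S},\Q_p(j))=0$. The local groups $H^1_f(K_v,\Q_p(1-j))$ vanish, so by duality $H^1_f(K,\Q_p(1-j))=0$.

\subsection{Proof of Theorem \ref{B}}
Put $W=V^\vee(1)$ and $n=\dim W$. The last two assertions follow from $H^1_f(F,W)=0$, by \eqref{euler} and Poitou--Tate duality. Suppose that $0\ne y\in H^1_f(F,W)$.

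Choose an algebraic character $\chi$ such that $W\chi$ is unitary. After an abelian CM extension we have $\mu_p\subset F$ and $\chi\chi^c=\epsilon^k$, and $W$ is irreducible on $\cH$. After a harmless extension, $W$ and $\chi$ are crystalline and $S$ is split. The weights of $W$ are negative and $\HT_{\tau c}(W)=-k-\HT_\tau(W)$, so they lie in $[1-k,-1]$. By Soul\'e's theorem, $W$ is not a Tate twist of a character of finite order. Hence $W^{\cH}=0$ and $k\ge3$.

The representation
\[
r=\chi\oplus W\chi\oplus\chi^{-c}
\]
is unitary, regular and potentially diagonalizable. Its constituents have weights $-k,0,k$. As $k-2$ is not among them, it suffices to extend $r$ to a full Selmer degenerate representation.

Number the summands $1,2,3$ and give them degrees $k/2,0,-k/2$, so that $\kappa=k/2$. Let $\Fil_0$ consist of the block diagonal matrices $(a,*,a)$. Let $\Fil_1$ be the sum of $\Fil_0$ and the blocks $(1,2),(2,1),(2,3),(3,2)$, and let $\Fil_2$ be everything. Then $\rho_r$ has values in $\Fil_0$, and $r(\cH)$ spans $\Fil_0$. Moreover $\fn^2=\gr_2$, with basis $e_{13},e_{31},e_{11}=-e_{33}$. Since $c$ acts by $x\mapsto-x^*$, we have
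\[
\gr_1=\Ind_F^{F^+}(W\oplus W^\vee),\qquad\gr_2=\psi\oplus\psi^{-1}\oplus\mathbf 1,
\]
where $\psi$ is the totally odd character of $G_{F^+}$ which extends $\epsilon^k$.

The group $H^2_f(\psi)$ is dual to $H^1_f(\psi^{-1}(1))$, which vanishes by Soul\'e's theorem. The group $H^2_f(\psi^{-1})$ is dual to $H^1_f(\psi(1))$. This vanishes by Soul\'e's theorem and the global Euler characteristic formula, as $\psi(1)$ is totally even. Finally $H^2_f(\mathbf 1)$ is dual to $\cO_{F^+}^\times\otimes E$. Thus
\[
\dim H^2_f(\gr_2)=d-1,\qquad\text{whereas}\qquad\dim H^1_f(F,W^\vee)\ge nd\quad\text{by \eqref{euler}}.
\]

For $x\in H^1_f(F,W^\vee)$ we try to lift $(y,x)$ from $\gr_1$ to its central extension $1+\fn$. Local Selmer lifts exist. At $v\nmid p$ an unramified class lifts to an unramified one, and the choice is immaterial because $H^1(G_v,\gr_2)=H^1_f(G_v,\gr_2)$ and $H^2(G_v,\gr_2)=0$. At $v\mid p$ we have $H^1_f(G_v,W)=0$. After conjugation by an element depending only on $y$, the cocycle is therefore supported in the blocks $(1,2),(2,3)$. Lemma \ref{cris} lifts it to a crystalline cocycle supported in $(1,2),(2,3),(1,3)$.

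The obstruction to a global lift which agrees with these local lifts up to $H^1_f(G_v,\gr_2)$ lies in $H^2_f(\gr_2)=H^2_f(\mathbf 1)$. It is represented by the $e_{11}$-components of the cup square of $(y,x)$ and of the local lifts. These components come from products of a $y$-block with an $x$-block, so for fixed $y$ the obstruction is linear in $x$. As $nd>d-1$, it vanishes for some $x\ne0$. We obtain a Selmer cocycle $\xi$.

The four blocks of $\gr_1$ are pairwise non-isomorphic as graded bimodules. By Lemma \ref{full}, $(r,\xi)$ is full. This contradicts Theorem \ref{main}. \qed

\subsection{Proof of Theorem \ref{A}}
The first assertion implies the second. Indeed, the local groups $H^2(G_v,V(j))$ vanish for large $j$, so duality gives $H^2(G_{F,S},V(j))=0$ for all large $j$. These groups are the specializations of $H^2_{\mathrm{Iw}}$, and they lie on every component of the Iwasawa algebra.

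Replace $F$ by a layer $F(\mu_{p^i})$ over which $V$ is a sum of representations that stay irreducible over all higher layers. These are irreducible on $\cH$, since $G_F/\cH$ is procyclic. So we may assume that $V$ is irreducible on $\cH$. Characters are polarizable and are covered by Theorem \ref{B}. Hence let $n\ge2$, so that $L\ge1$. Suppose that $0\ne y\in H^1_f(F,V^\vee(-m))$. By \eqref{euler} there is also a class $0\ne x\in H^1_f(F,V(m))$.

\paragraph{The representation $r$.}
Let $s$ be the unique integer with
\[
n^2-n\le s(2n+1)\le n^2+n .
\]
Then $1\le s\le n/2$. Put $D=4L+2$ and $k=2m-2L-1$, and note that $m\ge sD$.

Let $X_0$ be induced from a unitary character of a harmless cyclic extension of degree $s$ coming from $F^+$, with weights $D,2D,\dots,sD$ at the embeddings in a CM type. The ratios of the conjugates of this character are unitary of infinite order, so they have infinite order over the cyclotomic tower. By Mackey's criterion, $X_0$ and $V\otimes X_0$ are irreducible on $\cH$. Let $\eta$ be an algebraic character such that $\eta\eta^c\epsilon^k$ has finite order. Twisting by a character of $G_{F^+}$, we make $\eta\eta^c$ ramified at a prime $\ell\ne p$ above which $V$ and $X_0$ are unramified. Put
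\[
V_1=V(m)\otimes X_0\otimes\eta,\qquad V_2=X_0\otimes\eta,\qquad V_{i'}=(V_i^c)^\vee,\qquad r=V_1\oplus V_2\oplus V_{1'}\oplus V_{2'} .
\]
Then $r$ is unitary and potentially diagonalizable. Its four summands are pairwise non-isomorphic on $\cH$, by their dimensions and by inertia above $\ell$. After a harmless extension, $r$ is crystalline and $S$ is split.

We have $w(V_2)=k\ge6L+3$ and $|w(V_1)|\le4L+1$. So $k-2$ is not the weight of a constituent. It remains to check that $r$ is regular and to extend it to a full Selmer degenerate representation.

At a fixed embedding, the Hodge--Tate weights of the blocks have the following form, with $|h|,|h'|\le L$ and $|j|<s$:
\[
\begin{array}{ll}
\Hom(V_2,V_1): & m+h+jD>0,\\
\Hom(V_{1'},V_1): & 2L+1+h+h'+jD\quad(\text{positive if }j\ge0,\text{ negative if }j<0),\\
\Hom(V_{2'},V_1),\ \Hom(V_{1'},V_2): & 2L+1-m+h+jD<0,\\
\Hom(V_{2'},V_2): & -k+jD<0 .
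\end{array}
\]
Each summand is regular since $D>2L$, so $r$ is regular.

Let $P^+=\Hom(V_{1'}\oplus V_{2'},V_1\oplus V_2)$, and let $P^-$ be the opposite block. They are representations of $G_{F^+}$ of dimension $e^2$, where $e=s(n+1)$, and each complex conjugation fixes a subspace of dimension $e(e-1)/2$. By the table, $P^+$ has $n^2s(s+1)/2$ positive weights at each embedding. So \eqref{euler} gives
\begin{equation}\label{pos}
\begin{aligned}
h^1_f(P^+)-h^2_f(P^+)&=\tfrac{ds}2\bigl(n^2+n+1-s(2n+1)\bigr)>0,\\
h^1_f(P^-)-h^2_f(P^-)&=\tfrac{ds}2\bigl(s(2n+1)-n^2+n+1\bigr)>0 .
\end{aligned}
\end{equation}
This is the reason for the choice of $s$.

\paragraph{The filtration.}
We use the trivial grading. A \emph{pattern} is a triple $(\alpha_{11},\alpha_{12},\alpha_{22})$ among
\[
(1,0,1),\qquad(0,1,0),\qquad(0,1,2),\qquad(2,1,0),
\]
and we put $\alpha_{21}=\alpha_{12}$. Given patterns $\alpha^\pm$, let the diagonal blocks enter the filtration at step $0$, and the blocks $(1,2),(2,1),(1',2'),(2',1')$ at step $1$. Let $(i,j')$ enter at step $2+\alpha^+_{ij}$ and $(i',j)$ at step $2+\alpha^-_{ij}$. This filtration is multiplicative and $*$-stable.

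Write $\fn=\gr_1\oplus\fn^+\oplus\fn^-$, where $\fn^\pm$ comes from $P^\pm$. Both $\gr_1$ and $\fn^+\oplus\fn^-$ have square zero. Multiplication by $\gr_1$ carries a block of $\fn^\pm$ to an adjacent block exactly when $\alpha^\pm$ increases. Hence $\fn/\fn^2$ consists of $\gr_1$ and the blocks with $\alpha^\pm_{ij}=0$.

The classes $x,y$, tensored with the identity of $X_0$, define a Selmer cocycle $\xi_1$ in $1+\gr_1$. Twist the action on $\fn^\pm$ by $\xi_1$. Then $\fn^+$ is filtered by $\alpha^+$, with graded pieces
\[
P_{11}=\Hom(V_{1'},V_1),\quad P_{12}=\Hom(V_{2'},V_1)\oplus\Hom(V_{1'},V_2),\quad P_{22}=\Hom(V_{2'},V_2).
\]
It is crystalline above $p$ and split on inertia elsewhere. The extension between two adjacent pieces is given by $x$ or by $y$, according to its direction, and does not otherwise depend on the pattern.

\medskip\noindent\textbf{Claim.} \emph{For some pattern $\alpha^+$, there is a class in $H^1_f(\fn^+)$ with non-zero image in $H^1_f(P_{ij})$ whenever $\alpha^+_{ij}=0$.}

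The first two patterns give connecting maps
\[
\partial:H^1_f(P_{12})\to H^2_f(P_{11})\oplus H^2_f(P_{22}),\qquad\partial':H^1_f(P_{11})\oplus H^1_f(P_{22})\to H^2_f(P_{12}).
\]
If $\partial$ is not injective, the first pattern works. Otherwise \eqref{pos} gives $\dim\ker\partial'>\dim\coker\partial$. If $\ker\partial'$ lies in neither summand, it has an element with both components non-zero, and the second pattern works.

Suppose that $\ker\partial'\subset H^1_f(P_{11})$. Take the pattern $(0,1,2)$, and let $P'$ be the kernel of $\fn^+\to P_{11}$. The connecting map $H^1_f(P_{11})\to H^2_f(P')$ sends $\ker\partial'$ into
\[
\ker\bigl(H^2_f(P')\to H^2_f(P_{12})\bigr)=\coker\bigl(H^1_f(P_{12})\to H^2_f(P_{22})\bigr),
\]
which is a quotient of $\coker\partial$. So some non-zero element of $\ker\partial'$ lifts to $H^1_f(\fn^+)$. If $\ker\partial'\subset H^1_f(P_{22})$, use $(2,1,0)$ in the same way. This proves the claim.

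\medskip
The same argument applies to $\fn^-$. Let $z^\pm$ be the resulting cocycles. Then $\xi=(1+z^++z^-)\xi_1$ is a Selmer cocycle, and $(r,\xi)$ is full by Lemma \ref{full}. This contradicts Theorem \ref{main}. \qed

\subsection{Proof of Corollary \ref{cor}}
In case 1, Assumption \ref{ass} holds for almost all $\lambda$ by Fontaine--Laffaille theory. Note that a subquotient of a crystalline representation over a finite extension is already defined over the maximal unramified subextension, as one sees from filtered $\varphi$-modules. In case 3 the assumption is clear.

In case 2, $V_p\mathcal E$ is potentially diagonalizable by \cite[Lemma 4.4.1]{GK}, and hence so are its symmetric powers. If one of them is reducible on an open subgroup of $G_v$, it is potentially a successive extension of characters, and \cite[Lemma 1.4.3]{BLGGT} applies to its subquotients. The cohomology of $\mathcal E^g$ is a sum of Tate twists of symmetric powers. Over a totally real field these become polarizable on a CM quadratic extension. They are irreducible on $G_{F^{\mathrm{ab}}}$ if $\mathcal E$ has no complex multiplication. Otherwise they are sums of characters over a suitable CM extension.

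By Theorems \ref{A} and \ref{B}, it remains to see that $H^2(G_v,V)=0$ for the representations $V$ in question. Equivalently, $W=V^\vee(1)$ has no $G_v$-invariants. Above $p$ this holds because its Hodge--Tate weights are negative. At the other places $W$ is pure of some weight $k$, and it has $n$ distinct Hodge--Tate weights in $[1-k,-1]$. The Frobenius weights on its inertia invariants are therefore at least $k-(n-1)>0$. \qed

\section*{Appendix A: A lemma on embedding problems}
\begin{LemA}
Let $\Delta\to\Delta_0$ be a surjection of finite groups whose kernel $K$ is a $p$-group, and let $\psi_0:G_{F^+}\to\Delta_0$ be surjective. After a harmless extension, $\psi_0$ lifts to a homomorphism $\psi:G_{F^+}\to\Delta$ with $\psi(\cH)\supset K$.
\end{LemA}

\begin{proof}
Embed $\Delta$ in some $\GL_m(\Q)$, and let $\mathcal X/F^+$ be the twist of $\GL_m/K$ by $\psi_0$. It is smooth and geometrically connected. A point of $\mathcal X$ over an extension field determines a lift of $\psi_0$ over that field, up to conjugation by $K$. By Hilbert's Theorem 90 every lift arises in this way. Over a local field, the lift depends locally constantly on the point.

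As $K$ has odd order, $\mathcal X$ has points at all real places. For each $\gamma\in K$, choose a different place not above $p$ which splits completely in $F(\mu_{\#K})$ and in the field cut out by $\psi_0$. There $\psi_0$ has a tamely ramified lift sending a generator of inertia to $\gamma$. Moret-Bailly's theorem \cite[Proposition 3.1.1]{BLGGT} gives a point of $\mathcal X$ inducing these local lifts, over a totally real extension which is split at the chosen places and disjoint from any given finite extension.

Let $\psi$ be the resulting lift. The inertia groups at the chosen places lie in $\cH$, so $\psi(\cH)\cap K$ contains a $\Delta$-conjugate of every element of $K$. It is normalized by the image of $\psi$, which surjects onto $\Delta_0$. Hence it meets every conjugacy class of $K$, and so equals $K$.
\end{proof}

\end{document}
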